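\documentclass[a4paper]{scrartcl}

\usepackage{amssymb, amsthm, mathtools, cite}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\newcommand{\rr}{{\mathbb{R}}}
\newcommand{\cc}{{\mathbb{C}}}
\newcommand{\cp}{{\mathbb{C}_+}}
\newcommand{\ee}{{\mathbb{E}\,}}
\newcommand{\pp}{{\mathbb{P}}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ba}{\mathbf{a}}
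\newcommand{\be}{\mathbf{e}}
\newcommand{\tp}{\mathsf{T}}
\newcommand{\av}[1]{\langle #1 \rangle}

\begin{document}
\title{\raggedright Wigner-Dyson Statistics in the Embedded Gaussian Ensembles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\minisec{Abstract}
We study $n$ fermions or bosons in $L \to \infty$ orbitals with a real or complex Gaussian $k$-body interaction. For $2k > n$ we prove that the local eigenvalue statistics at every bulk energy are those of the GOE or GUE, which establishes the prediction of Benet, Rupp, and Weidenm\"{u}ller for this whole range and includes the two-body random ensemble with three particles. We also show that every bulk eigenfunction is completely delocalized in Fock space and is thermal for all observables of $n-k$ particles. The proof controls the partial traces of the resolvent by martingale estimates along random characteristic curves.
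\bigskip

\section{Introduction}
The embedded Gaussian ensembles describe $n$ identical particles that occupy $L$ degenerate orbitals and interact through a random $k$-body force. They were introduced by French and Wong~\cite{FW}, Bohigas and Flores~\cite{BF}, and Mon and French~\cite{MF} to meet a basic objection to the use of random matrices in nuclear physics: a matrix from the Gaussian Orthogonal Ensemble couples all particles at once, whereas physical forces do not. Whether interactions of lower rank still produce Wigner-Dyson level statistics has been the central question about these models ever since. We refer to~\cite{BW,Kota} for its history. The complex Sachdev-Ye-Kitaev model is, up to normal ordering, a member of the same family.

To define the Hamiltonian, let $\cH_j$ be the $j$-th antisymmetric (for fermions) or symmetric (for bosons) tensor power of $\cc^L$, equipped with its occupation number basis. We write
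\[r = n - k, \qquad N = \dim \cH_n, \qquad d = \dim \cH_r,\]
so that $r$ counts the spectators of each interaction. The inclusion $V: \cH_n \to \cH_k \otimes \cH_r$ is an isometry with real entries. Let $X$ be drawn from the GOE ($\beta = 1$) or GUE ($\beta = 2$) on $\cH_k$, with off-diagonal entries of variance one. The embedded ensemble is the $N \times N$ matrix
\begin{equation}\label{eq:hdef}
H = \sqrt{\frac{d}{N}} \; V^* (X \otimes 1) V.
\end{equation}
In second quantization, $H$ is a constant multiple of $\sum_{I,J} X_{IJ} \, a_I^* a_J$, where $a_I^*$ creates the $k$-particle basis state $I$. Likewise, an operator $x$ on $\cH_r$ defines the $r$-body observable
\[\cJ(x) = V^*(1 \otimes x)V.\]

The global spectrum of $H$ is well understood. For fermions with fixed $n$ and $k$, the density of states converges as $L \to \infty$, and the limit is the semicircle law exactly when $2k > n$~\cite{BRW,SM}. Related results for spin systems and for the SYK model are in~\cite{ES,FTW}. On the basis of a supersymmetric saddle point calculation, Benet, Rupp, and Weidenm\"{u}ller~\cite{BRW} predicted Wigner-Dyson statistics throughout the range $2k > n$; see also the discussion by Srednicki~\cite{Sred02}. We are not aware of a proof for any fixed $k < n$. The difficulty is that $H$ contains only about $L^{2k}$ independent parameters, far fewer than its $N^2 \approx L^{2n}$ entries. Its covariance is therefore highly degenerate, which rules out the universality theorems for correlated matrices~\cite{AEK,Che,EKS}. The bounds of Bandeira, Boedihardjo, and van Handel~\cite{BBvH} apply to every Gaussian matrix, but here they only resolve scales far above the level spacing $N^{-1}$. The main results of this paper reach that scale and confirm the prediction of~\cite{BRW}.

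All limits below are taken as $L \to \infty$, and $n$ and $k$ may depend on $L$. We only ask that the spectators carry less than half of the entropy of the system.

\begin{assumption}\label{ass} We have $1 \le k \le n \le L/2$, and $d^2 \le N^{1-\delta}$ for some fixed $\delta \in (0,1)$.
\end{assumption}

For fixed $n$ and $k$, this is equivalent to $2k > n$. It also allows a positive density of particles, for instance fermions at half filling with $k \geq 4n/5$.

We fix a compact interval $W \subset (-2,2)$. Let $\av{\cdot}$ and $\tr$ be the normalized traces on $\cH_n$ and $\cH_r$, let $m$ be the Stieltjes transform of the semicircle law on $[-2,2]$, and set
\[G(z) = (H-z)^{-1}, \qquad S(z) = \av{G(z)}.\]
The eigenvalues of $H$ are denoted by $\lambda_i$, and $\{\psi_i\}$ is a corresponding orthonormal eigenbasis. An event has \emph{overwhelming probability} if its complement has probability at most $N^{-p}$ for every $p > 0$ and all sufficiently large $L$.

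\begin{theorem}\label{thm:local} Suppose Assumption~\ref{ass} holds, let $\alpha \in (0, \delta/4]$, and let $f \in \cH_n$ be a deterministic unit vector. The following statements hold with overwhelming probability, uniformly in $f$.
\begin{enumerate}
\item The semicircle law holds locally: for all $z \in W + i[N^{-1+\alpha}, 1]$,
\[|S(z) - m(z)| \le N^{-\alpha/2}, \qquad |\langle f, G(z) f \rangle - m(z)| \le N^{-\alpha/3}.\]
\item The eigenfunctions in $W$ are completely delocalized:
\[\sup_{\lambda_i \in W} |\langle f, \psi_i \rangle|^2 \le 2N^{-1+\alpha}.\]
\item The eigenfunctions in $W$ are thermal: for all $\lambda_i, \lambda_j \in W$ and all operators $x$ on $\cH_r$,
\[\left| \langle \psi_i, \cJ(x) \psi_j \rangle - \delta_{ij} \tr x \right| \le N^{-\delta/10} (\tr x^* x)^{1/2}.\]
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:sine} Suppose Assumption~\ref{ass} holds. Let $E \in (-2,2)$ and $\varrho = \frac{1}{2}\sqrt{4-E^2}$. Then
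\[\sum_i \delta_{N\varrho(\lambda_i - E)}\]
converges in distribution, with respect to the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$. This is the bulk limit of the GOE if $\beta = 1$ and of the GUE if $\beta = 2$.
\end{theorem}

By the union bound, the second point of Theorem~\ref{thm:local} holds for all occupation number states at once. The third point is a form of the eigenstate thermalization hypothesis~\cite{Deutsch,Sred94}, which was proved for Wigner matrices in~\cite{CES}. Because it is simultaneous in $x$, it shows that the $r$-particle density matrix of every bulk eigenfunction is within $N^{-\delta/10}$ of the maximally mixed state in trace norm. For fixed $n$ and $k$, Theorem~\ref{thm:local} cannot extend to $2k \le n$, where even the global semicircle law fails. Theorem~\ref{thm:sine} may well remain true for all $k \geq 2$, but we prove nothing in that range. In particular, the two-body ensemble with four or more particles remains open.

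Our method comes from the work of von Soosten and Warzel on the Rosenzweig-Porter model~\cite{vSW} (see also~\cite{vSW2}). We realize $H$ as the endpoint of a Brownian motion $H_t$ and follow its resolvent along the \emph{random} characteristic curves
\begin{equation}\label{eq:char}
\dot{z}_t = -S_t(z_t), \qquad S_t(z) = \av{(H_t - z)^{-1}},
\end{equation}
on which it is almost a martingale. Random curves suit the present problem well. For fixed $n$, the trace of $X$ alone shifts the spectrum by about $d$ level spacings, so the eigenvalues are not rigid, and the curves~\eqref{eq:char} follow such collective fluctuations automatically.

The new work lies in bounding the martingales, which in~\cite{vSW} only takes the Ward identity. Here the drift is governed by the partial trace of the resolvent over $k$ particles, while the quadratic variations are governed by the complementary partial trace over $r$ particles. The direct estimate for the fluctuations of the latter reproduces the bound that one wants to prove, with no gain. We obtain a gain by showing that the covariance of the noise, compressed to a spectral window, differs from that of the GUE by an operator with controlled Hilbert-Schmidt norm. In the end, the third point of Theorem~\ref{thm:local} says that the spectators carry almost no information about the eigenfunctions. This is an approximate Knill-Laflamme condition~\cite{KL}, and it makes the noise act on neighboring eigenfunctions like a full GOE or GUE matrix.

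Several other ideas are borrowed. Deterministic characteristics go back to Pastur~\cite{Pastur} and were used for local laws by Huang and Landon~\cite{HL}. Products of resolvents were followed along such curves by Cipolloni, Erd\H{o}s, and Henheik~\cite{CEH} and by Yau and Yin~\cite{YY}, where versions of the Riccati equation~\eqref{eq:riccati} appear. Ergodicity of eigenvectors served as an input for universality in~\cite{BEYY}. Finally, we identify the limit in Theorem~\ref{thm:sine} by the recent loop equation criterion of Bourgade and Huang~\cite{BH}. This is the only deep result that we quote, and Theorem~\ref{thm:local} does not depend on it.

Section~\ref{sec:char} sets up the characteristic curves and a stopping time. Section~\ref{sec:two} treats products of two resolvents, and Section~\ref{sec:one} removes the stopping time and proves Theorem~\ref{thm:local}. Theorem~\ref{thm:sine} is deduced in Section~\ref{sec:sine}. A deterministic spectral gap used along the way is verified in Section~\ref{sec:gap}.

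\section{Characteristic Curves}\label{sec:char}
We begin with the covariance of $H$. For an operator on any Hilbert space, $\|\cdot\|$, $\|\cdot\|_1$, and $\|\cdot\|_2$ are the operator, trace, and Hilbert-Schmidt norms. Let $\cA$ be the space of operators on $\cH_r$ with the norms $|x|_p = (\tr |x|^p)^{1/p}$. We regard $\cA$ as a Hilbert space under $|\cdot|_2$ and write $P$ for the projection onto its traceless elements. Define the completely positive maps
\[\cE(R) = \frac{d}{N} \Tr_{\cH_k} (VRV^*), \qquad \Gamma(R) = \frac{d}{N} \Tr_{\cH_r} (VRV^*),\]
whose values act on $\cH_r$ and $\cH_k$, respectively. Then $\tr (x\, \cE(R)) = \av{\cJ(x) R}$. Since $U(L)$ acts irreducibly on each $\cH_j$ and $N \le d \dim \cH_k$, Schur's lemma gives
\begin{equation}\label{eq:unital}
\cE(1) = 1, \qquad \Gamma(1) = \frac{d}{\dim \cH_k} \le \frac{d^2}{N}.
\end{equation}
Thus $\cE\cJ$ is a positive operator on $\cA$ that commutes with $P$. We show in Section~\ref{sec:gap} that
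\begin{equation}\label{eq:gap}
\|\cE\cJ P\| \le 3/4.
\end{equation}
We will freely use the Schwarz inequalities $\cJ(x)^*\cJ(x) \le \cJ(x^*x)$ and, for completely positive $\Phi$,
\[\|\Phi(RBR')\| \le \|B\| \, \|\Phi(RR^*)\|^{1/2} \|\Phi(R'^*R')\|^{1/2}.\]

Choose an orthonormal basis $\{c\}$ of $\cA$ that contains $1$ and consists of Hermitian matrices with $c^\tp = \varsigma_c c$, $\varsigma_c = \pm 1$. In terms of the matrix units $e_{uv}$,
\begin{equation}\label{eq:swap}
\sum_c c \otimes c = d \sum_{u,v} e_{uv} \otimes e_{vu}.
\end{equation}
Hence $\sum_c cxc = d \Tr x$ and $\sum_c \varsigma_c\, cxc = d\, x^\tp$. Setting $O_c = \cJ(c)$, we obtain
\begin{equation}\label{eq:dual}
\frac{1}{N} \sum_c O_c R O_c = V^* (\Gamma(R) \otimes 1) V.
\end{equation}

Replacing $X$ by a matrix Brownian motion in~\eqref{eq:hdef} gives a process $H_t = \sum_\nu H^\nu B_\nu(t)$, with deterministic Hermitian $H^\nu$ and independent standard Brownian motions $B_\nu$. We identify $H$ with $H_1$. The Gaussian identities $\ee XbX = \Tr b + (2-\beta) b^\tp$ and $\ee (\Tr Xb)(\Tr Xb') = \Tr b(b' + (2-\beta) b'^\tp)$ now become
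\begin{align}
\sum_\nu H^\nu R H^\nu &= \cJ\cE(R) + \cT(R), \qquad \cT(R) = \frac{2-\beta}{N} \sum_c \varsigma_c\, O_c R^\tp O_c, \label{eq:selfenergy}\\
\sum_\nu (\Tr H^\nu R)(\Tr H^\nu R') &= \frac{1}{N} \sum_c \Tr O_c R O_c \left(R' + (2-\beta) R'^\tp\right), \label{eq:cov}
\end{align}
and $\ee |\Tr Xb|^2 \le 2\|b\|_2^2$ becomes
\begin{equation}\label{eq:var}
\sum_\nu |\Tr H^\nu R|^2 \le \frac{2}{N} \sum_c \Tr O_c R O_c R^*.
\end{equation}
The terms with $c = 1$ are exactly those of the GOE or GUE on $\cH_n$.

Let $G_t(z) = (H_t - z)^{-1}$ and $Y_t(z) = \cE(G_t(z)) - S_t(z) = P\cE(G_t(z))$. If $z_t$ solves~\eqref{eq:char}, It\^{o}'s lemma and~\eqref{eq:selfenergy} show that $G = G_t(z_t)$ satisfies
\begin{equation}\label{eq:ito}
dG = -G \, dH \, G + GZG \, dt, \qquad Z = \cJ(Y) + \cT(G).
\end{equation}
The scalar part of the self-energy has been absorbed by the motion of $z_t$.

We next describe the spectral domain. The map $w \mapsto w + t/w$ sends $\{w \in \cp: |w|^2 > t\}$ conformally onto $\cp$. Its inverse $w_t(z)$ gives the Stieltjes transform $m_t(z) = -1/w_t(z)$ of the semicircle law with variance $t$. Let $\kappa = \min_{E \in W} \frac{1}{4}\sqrt{4-E^2}$ and $\eta_* = N^{-1+\alpha}$. For $t \in [0,1]$, set
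\[\cD_t = \left\{z \in \cp: \im z \geq \eta_*, \ \im w_t(z) \geq \kappa(1+t), \ |w_t(z)| \le 5 - t\right\}.\]
The set of all $(t,z)$ with $z \in \cD_t$ is compact. On it, $\im m_t \geq \kappa/25$, $|m_t| \le 1/\kappa$, and $|1 - t/w_t^2| \geq \kappa^2/25$. Since $w_t' = (1 - t/w_t^2)^{-1}$ has positive real part, $\im w_t(z)$ increases with $\im z$. This implies $W + i[\eta_*, 1] \subset \cD_1$. It also implies
\begin{equation}\label{eq:vertical}
z \in \cD_t, \quad \im z \le y \le \kappa/2 \quad \Longrightarrow \quad \re z + iy \in \cD_t,
\end{equation}
because $\im w \geq \kappa$ and $|w| \geq 2$ force $\im (w + t/w) \geq 3\kappa/4$.

For $z, z' \in \cc \setminus \rr$, define operators on $\cA$ by
\[h_t(z,z')\, x = \cE\left(G_t(z) \cJ(x) G_t(z')\right), \qquad h_t^\circ(z,z') = P h_t(z,z') P.\]
Our control parameters are
\[\Psi = N^{-\alpha} = \frac{1}{N\eta_*}, \qquad K = N^{\alpha/100},\]
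and $\alpha \le \delta/4$ guarantees that $d^2 \le N\Psi^4$. We aim to prove that
\begin{align}
\|\Gamma(G_t(z))\| &\le K\Psi, & \|Y_t(z)\| &\le K^2\Psi, \label{eq:b1}\\
|S_t(z) - m_t(z)| &\le K^3\Psi, & |\langle f, G_t(z) f\rangle - S_t(z)| &\le K\Psi^{1/2}, \label{eq:b2}\\
\|h_t^\circ(z,z')\|_2 &\le K\left(d + \frac{\Psi}{|\im z| \wedge |\im z'|}\right), & |\Tr h_t^\circ(z,z')| &\le K^5 N\Psi^3 \label{eq:b3}
\end{align}
for all $z, z'$ in $\cD_t$ or its complex conjugate. Let $\tau$ be the infimum of the times $t \in [0,1]$ at which one of these bounds fails, with $\tau = 1$ if there is no such time. All six inequalities are strict at $t = 0$ when $L$ is large, so $\tau > 0$. They remain valid at $t = \tau$ by continuity, since a point $w + \tau/w \in \cD_\tau$ is the limit of the points $w + t/w \in \cD_t$ as $t \uparrow \tau$.

From now on, $C$ denotes constants that depend only on $\alpha$, $\delta$, and $W$, and $a \lesssim b$ means $a \le C(\log N)^C b$. Let $\tilde{\cD} \subset \cD_0$ be an $N^{-20}$-net with at most $CN^{40}$ points. We write $z_t(w)$ for the solution of~\eqref{eq:char} with $z_0 = w$, and stop it at
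\[\tau_w = \tau \wedge \inf\{t: \dist(z_t(w), \cD_t) > N^{-10}\}.\]
The left sides of \eqref{eq:b1}--\eqref{eq:b3} are $N^5$-Lipschitz, so these bounds hold up to a factor of $2$ along the stopped curves. Differentiating $z_t = w_t(z_t) + t/w_t(z_t)$ gives
\begin{equation}\label{eq:wdot}
\frac{d}{dt} w_t(z_t) = \frac{m_t(z_t) - S_t(z_t)}{1 - t/w_t(z_t)^2}.
\end{equation}
The next lemma, modeled on~\cite[Theorem 2.3]{vSW}, reduces our task to the curves starting in $\tilde{\cD}$.

\begin{lemma}\label{lem:net} For every $z \in \cD_\tau$ there is $w \in \tilde{\cD}$ with $\tau_w = \tau$ and $|z_\tau(w) - z| \le N^{-18}$.
\end{lemma}
\begin{proof} Solve~\eqref{eq:char} backwards from $z$ at time $\tau$. The imaginary part increases in this direction. Whenever the curve is in $\cD_t$, the speed~\eqref{eq:wdot} is at most $CK^3\Psi < \kappa$, while the constraints on $w_t$ in $\cD_t$ relax at speed at least $\kappa$. The curve therefore stays in $\cD_t$ and ends at some $w' \in \cD_0$. Pick $w \in \tilde{\cD}$ with $|w - w'| \le N^{-20}$. Every Stieltjes transform obeys
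\[|S_t(\zeta) - S_t(\zeta')| \le \frac{|\zeta - \zeta'|}{2}\left(\frac{\im S_t(\zeta)}{\im \zeta} + \frac{\im S_t(\zeta')}{\im \zeta'}\right),\]
and $\im S_t(z_t) = -\frac{d}{dt} \im z_t$. Gr\"{o}nwall's inequality thus gives, for $t \le \tau_w$,
\[|z_t(w) - z_t(w')| \le |w - w'| \left(\frac{\im w \, \im w'}{\im z_t(w) \im z_t(w')}\right)^{1/2} \le CN^{-19}.\]
Since $z_t(w') \in \cD_t$ for all $t \le \tau$, continuity rules out $\tau_w < \tau$.
\end{proof}

For the rest of this section and the next, fix two points $w_1, w_2$ in $\tilde{\cD}$ or its conjugate, where conjugate points have conjugate curves and equal stopping times. For $t \le \sigma = \tau_{w_1} \wedge \tau_{w_2}$, let $G_i, S_i, Y_i, Z_i$ be evaluated at $z_t(w_i)$ and put
\[\eta_i = |\im z_t(w_i)|, \qquad \eta = \eta_1 \wedge \eta_2.\]
By~\eqref{eq:b2}, the speeds $-\dot{\eta}_i = |\im S_i|$ lie in $[1/C, C]$. Consequently,
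\begin{equation}\label{eq:integrals}
\frac{1}{N\eta} \le 2\Psi, \qquad \int_0^t \frac{ds}{\eta(s)} \le C\log N, \qquad \int_0^t \frac{ds}{\eta(s)^2} \le \frac{C}{\eta(t)}.
\end{equation}
We factor out the size of the resolvents by setting
\[A = |G_1| + |G_2|, \qquad U_i = G_i A^{-1}, \qquad \Theta x = A^{1/2} \cJ(x) A^{1/2}, \qquad A_c = \Theta c.\]
The $U_i$ are contractions that commute with $A$. The adjoint of $\Theta$ with respect to the normalized traces is $\Theta^* B = \cE(A^{1/2}BA^{1/2})$, so the positive operator $\ba = P\Theta^*\Theta P$ has the matrix $(\av{A_c A_{c'}})_{c,c' \neq 1}$.

\begin{lemma}\label{lem:apriori} For $t \le \sigma$ we have
\begin{gather}
\|\cE(A)\| + \langle f, Af \rangle \lesssim 1, \qquad \|\Gamma(A)\| \lesssim K\Psi, \label{eq:a1}\\
\|\Theta\|^2 \lesssim \frac{1}{\eta}, \qquad \|\ba\|_2 \lesssim K\left(d + \frac{\Psi}{\eta}\right), \qquad \|\ba\|_1 \lesssim K^5N\Psi^3, \label{eq:a2}\\
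\Big\|\sum_c A_c^2\Big\| \lesssim \frac{NK\Psi}{\eta}, \qquad \|\cT(G_i)\| \lesssim K\Psi, \qquad \|Z_i\| \lesssim K^2\Psi. \label{eq:a3}
\end{gather}
\end{lemma}
\begin{proof} For $z = E + iy \in \cD_t$, a dyadic decomposition of the spectrum shows that
\begin{equation}\label{eq:dyadic}
|G_t(z)| \le C + C \sum_{j \geq 0: \, 2^j y \le \kappa/2} \im G_t(E + i2^j y).
\end{equation}
By~\eqref{eq:vertical}, all points on the right lie in $\cD_t$. Moving $z$ by $N^{-10}$ changes $|G_t(z)|$ by at most a factor of $2$. Hence $A \le C\sum_j R_j$ with at most $C\log N$ terms, each equal to $1$ or to $\im G_t(\zeta)$ for some $\zeta \in \cD_t$ with $\im \zeta \geq \eta/2$. Now~\eqref{eq:a1} follows from \eqref{eq:unital}, \eqref{eq:b1}, and~\eqref{eq:b2}.

The first bound in~\eqref{eq:a2} follows from $\av{A\cJ(x)A\cJ(x)^*} \le \|A\| \tr(\cE(A)xx^*)$. For $R, R' \geq 0$, let $\ba(R,R')$ be the positive operator with quadratic form $\av{\cJ(Px)^* R \cJ(Px) R'}$. It is monotone in both arguments, so $\ba = \ba(A,A) \le C\sum_{j,l} \ba(R_j, R_l)$. If neither argument is $1$, then $\ba(R_j,R_l)$ is a linear combination of four operators covered by~\eqref{eq:b3}. Otherwise the Schwarz inequality gives $\|\ba(R_j,R_l)\| \le C$, and its Hilbert-Schmidt and trace norms are at most $Cd$ and $Cd^2$. This proves~\eqref{eq:a2}.

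By~\eqref{eq:dual}, $\|\sum_c O_cAO_c\| \le N\|\Gamma(A)\|$, which gives the first bound in~\eqref{eq:a3}. If $\beta = 1$, then $G_i^\tp = G_i = A^{1/2}U_iA^{1/2}$, and the Cauchy-Schwarz inequality yields $\|\cT(G_i)\| \le N^{-1}\|\sum_c O_cAO_c\|$. The bound on $Z_i$ now follows from~\eqref{eq:b1}.
\end{proof}

All quadratic variations below are expressed in terms of
\[\cV(B) = \sum_\nu \big|\Tr H^\nu A^{1/2}BA^{1/2}\big|^2.\]
Separating the term $c = 1$ in~\eqref{eq:var} gives
\begin{equation}\label{eq:split}
\cV(B) \le \frac{2}{N} \Tr ABAB^* + \frac{2}{N} \Tr \cC(B)B^*, \qquad \cC(B) = \sum_{c \neq 1} A_cBA_c.
\end{equation}
We need one estimate for a single matrix $B$ and a better one for families that point in many directions.

\begin{lemma}\label{lem:variance} Let $t \le \sigma$. As an operator on Hilbert-Schmidt space, $\cC$ satisfies $\|\cC\| \lesssim NK\Psi/\eta$ and $\|\cC\|_2 = N\|\ba\|_2$. Moreover,
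\begin{equation}\label{eq:v1}
\cV(B) \lesssim \frac{K\Psi}{\eta} \|B\|_2^2,
\end{equation}
and every finite family $\{B_j\}$ with Gram matrix $Q = (\Tr B_j^*B_l)_{j,l}$ satisfies
\begin{equation}\label{eq:v2}
\Big|\sum_j \Tr \cC(B_j)B_j^*\Big| \le N\|\ba\|_2 \|Q\|_2.
\end{equation}
\end{lemma}
\begin{proof} The Cauchy-Schwarz inequality gives
\begin{equation}\label{eq:cs}
\sum_c |\Tr A_cBA_cB'| \le \sum_c \|A_cB\|_2\|A_cB'\|_2 \le \Big\|\sum_c A_c^2\Big\| \|B\|_2\|B'\|_2.
\end{equation}
With~\eqref{eq:a3}, this proves the bound on $\|\cC\|$ and~\eqref{eq:v1}. The matrix of $\cC$ is $\sum_{c \neq 1} A_c \otimes \bar{A}_c$, so $\|\cC\|_2^2 = \sum_{c,c' \neq 1} (\Tr A_cA_{c'})^2 = N^2\|\ba\|_2^2$. The sum in~\eqref{eq:v2} is the trace of the product of $\cC$ with $\sum_j |B_j\rangle\langle B_j|$, and the latter operator has the same nonzero eigenvalues as $Q$.
\end{proof}

We say that a matrix martingale $dM = \sum_\nu D_\nu \, dB_\nu$ with $M_0 = 0$ has \emph{rate} at most $v$ if $\sum_\nu \|D_\nu u\|^2 \le v$ and $\sum_\nu \|D_\nu^* u'\|^2 \le v$ for all unit vectors $u, u'$. Scalars and vectors count as matrices with one column. The following is a form of the matrix Freedman inequality~\cite{Tropp,BGM}.

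\begin{lemma}\label{lem:martingale} Let $F > 0$ be a deterministic nonincreasing function with $F(y) \le 2F(2y)$. Suppose $M$ has at most $N^2$ rows and columns and rate $\lesssim F(\eta)^2/\eta$ up to time $\sigma$. Then, with overwhelming probability, $\|M_t\| \lesssim F(\eta(t))$ for all $t \le \sigma$.
\end{lemma}
\begin{proof} Passing to the Hermitian dilation, we may assume $D_\nu = D_\nu^*$. Fix a dyadic number $y$ and stop $M$ at $\sigma$ or when $\eta$ reaches $y$. By~\eqref{eq:integrals}, $[M]_t = \int_0^t \sum_\nu D_\nu^2 \, ds$ is bounded by a deterministic number $b^2 \lesssim F(y)^2$. For Hermitian $R, D$ and $s \in [0,1]$ we have $\Tr e^{sR}De^{(1-s)R}D \le \Tr e^RD^2$. It\^{o}'s lemma therefore shows that $\Tr \exp(\theta M_t - \theta^2[M]_t/2)$ is a supermartingale for every real $\theta$. The maximal inequality gives
\[\pp\Big(\sup_t \|M_t\| > b\log N\Big) \le CN^2 e^{-(\log N)^2/2},\]
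and we conclude by a union bound over the $C\log N$ relevant values of $y$.
\end{proof}

\section{Two-Resolvent Bounds}\label{sec:two}
The operator $h = h_t(z_t(w_1), z_t(w_2))$ describes how $r$-body observables propagate. It is of size $1/\eta$ on the identity when $w_2 = \bar{w}_1$, and we will show that it is much smaller on traceless observables. Its deterministic approximation there is
\[g_t = \cE\cJ P \left(w_1w_2 - t\,\cE\cJ P\right)^{-1},\]
which solves $\dot{g} = g^2$ with $g_0 = h_0P$. By~\eqref{eq:wdot}, $w_t(z_t)$ moves by at most $CK^3\Psi$ along a stopped curve. Since $|w_t(z_t)|^2 > t$, it follows that $t \le (1 + o(1))|w_1w_2|$ for $t \le \sigma$. The gap~\eqref{eq:gap} thus gives $\|g_t\| \le C$.

\begin{theorem}\label{thm:two} With overwhelming probability, for all $w_1, w_2$ and all $t \le \sigma$,
\begin{enumerate}
\item $\|hP - g\| \lesssim K^2\Psi/\eta$,
\item $\|h^\circ\|_2 \lesssim d + \Psi/\eta$, and
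\item $|\Tr h^\circ| \lesssim K^4N\Psi^3$.
\end{enumerate}
\end{theorem}
\begin{proof} There are polynomially many pairs $w_1, w_2$, so it suffices to treat one. By~\eqref{eq:ito} and~\eqref{eq:selfenergy},
\begin{equation}\label{eq:riccati}
dh = (h^2 + \be) \, dt + dM,
\end{equation}
where $h^2$ comes from the term $\cJ\cE$ in the covariation of $G_1$ and $G_2$, and
\[\be\, x = \cE\Big(G_1Z_1G_1\cJ(x)G_2 + G_1\cJ(x)G_2Z_2G_2 + G_1\cT\big(G_1\cJ(x)G_2\big)G_2\Big).\]
Since $A$ is real when $\beta = 1$, we can write $\be = \Theta^*\cL\Theta$ with
\[\cL(B) = U_1A^{1/2}Z_1A^{1/2}B' + B'A^{1/2}Z_2A^{1/2}U_2 + \frac{2-\beta}{N}\sum_c \varsigma_c\, U_1A_cB'^\tp A_cU_2\]
and $B' = U_1BU_2$. By~\eqref{eq:a3} and~\eqref{eq:cs}, $\|\cL\| \lesssim K^2\Psi/\eta$. H\"{o}lder's inequality for Schatten norms then yields
\begin{equation}\label{eq:ebound}
\|\be\| \lesssim \frac{K^2\Psi}{\eta^2}, \qquad \|P\be P\|_p \lesssim \frac{K^2\Psi}{\eta}\|\ba\|_p \quad (p = 1,2).
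\end{equation}
The martingale is given by
\begin{equation}\label{eq:hmart}
\begin{split}
\tr (y \, dM x) &= -\frac{1}{N} \Tr \left( dH \, A^{1/2} B(x,y) A^{1/2} \right),\\
B(x,y) &= U_1(\Theta x)U_2(\Theta y)U_1 + U_2(\Theta y)U_1(\Theta x)U_2.
\end{split}
\end{equation}

\emph{The operator norm.} If $|x|_2 = 1$, then $\|\Theta x\|_2^2 \lesssim N/\eta$. Hence~\eqref{eq:v1} and~\eqref{eq:a3} give
\[\frac{1}{N^2}\sum_c \cV(B(x,c)) \lesssim \frac{K\Psi}{N^2\eta} \Big\|\sum_c A_c^2\Big\| \|\Theta x\|_2^2 \lesssim \frac{K^2\Psi^2}{\eta^3},\]
and the same holds for $B(c,x)$. This bounds the rate of $M$, so $\|M\| \lesssim K\Psi/\eta$ by Lemma~\ref{lem:martingale}. The difference $\xi = hP - g$ vanishes at $t = 0$ and solves
\[d\xi = (h\xi + \xi g + \be P) \, dt + dM \, P.\]
Using~\eqref{eq:ebound} and~\eqref{eq:integrals}, we get
\begin{equation}\label{eq:gron}
\|\xi_t\| \le C(\log N)^C\frac{K^2\Psi}{\eta(t)} + \int_0^t (\|h_s\| + C)\|\xi_s\| \, ds.
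\end{equation}
Here the precise constant in the bound for $\|h\|$ matters. By the Cauchy-Schwarz and Schwarz inequalities,
\[|\av{\cJ(y)G_1\cJ(x)G_2}|^2 \le \tr\big(y^*y\,\cE(G_1G_1^*)\big) \tr\big(x^*x\,\cE(G_2G_2^*)\big),\]
and the Ward identity gives $\|\cE(G_iG_i^*)\| \le (|\im S_i| + \|Y_i\|)/\eta_i$. Therefore
\[\|h\| \le \frac{1}{2}\sum_{i = 1,2} \frac{-\dot{\eta}_i + 2K^2\Psi}{\eta_i},\]
so that for $s \le t$
\[\exp \int_s^t \|h_u\| \, du \le C\left(\frac{\eta_1(s)\eta_2(s)}{\eta_1(t)\eta_2(t)}\right)^{1/2} \le C\left(1 + \frac{t-s}{\eta(t)}\right) \le C\frac{\eta(s)}{\eta(t)}.\]
Gr\"{o}nwall's inequality applied to~\eqref{eq:gron} now proves the first claim.

\emph{The Hilbert-Schmidt norm.} Projecting~\eqref{eq:riccati} on both sides gives
\begin{equation}\label{eq:riccati0}
dh^\circ = \left((h^\circ)^2 + Ph(1-P)hP + P\be P\right) dt + P \, dM \, P.
\end{equation}
We have $(1-P)hP = (1-P)\xi$. Since $G_1$ and $G_2$ commute, $\tr(x \, h1) = \tr(hx)$, so $Ph(1-P)$ has the same norm as $(1-P)hP$. The middle term in~\eqref{eq:riccati0} thus has rank at most one and norm at most $\|\xi\|^2$. In each of our three norms, its time integral is
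\begin{equation}\label{eq:rankone}
\lesssim K^4\Psi^2/\eta \lesssim K^4N\Psi^3.
\end{equation}

Viewed as a vector, $PMP$ has rate at most $N^{-2}\sum_{c,c' \neq 1} \cV(B(c,c'))$. The two terms in~\eqref{eq:hmart} are treated alike, so consider the family $B_{cc'} = U_1A_cU_2A_{c'}U_1$ with $c, c' \neq 1$. First,
\[\sum_{c,c' \neq 1} \Tr AB_{cc'}AB_{cc'}^* \le \|A\|^2 \Big\|\sum_c A_c^2\Big\| \sum_{c \neq 1}\|A_c\|_2^2 \lesssim \frac{N^2K\Psi}{\eta^3}\|\ba\|_1.\]
Second, each entry of the Gram matrix $Q$ is the trace of a product of four matrices $A_c$, separated by fixed contractions $U$. Write $|\Tr R|^2 = \Tr (R \otimes \bar{R})$ and sum over the four indices. This expresses $\|Q\|_2^2$ as the trace of a product of four copies of $\sum_{c \neq 1} A_c \otimes \bar{A}_c$, separated by the contractions $U \otimes \bar{U}$. Hence $\|Q\|_2 \le \|\cC\|\|\cC\|_2$. By~\eqref{eq:split}, Lemma~\ref{lem:variance}, and~\eqref{eq:a2}, the rate is
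\[\lesssim \frac{K\Psi}{N\eta^3}\|\ba\|_1 + \frac{K\Psi}{\eta}\|\ba\|_2^2 \lesssim \frac{K^6\Psi^4}{\eta^3} + \frac{K^3\Psi}{\eta}\left(d + \frac{\Psi}{\eta}\right)^2 \lesssim \frac{1}{\eta}\left(d + \frac{\Psi}{\eta}\right)^2.\]
Lemma~\ref{lem:martingale} gives $\|PMP\|_2 \lesssim d + \Psi/\eta$. The same bound holds for $h_0^\circ$ and, by~\eqref{eq:rankone} and~\eqref{eq:ebound}, for the integrals of the last two drift terms in~\eqref{eq:riccati0}. Finally, $\|(h^\circ)^2\|_2 \le \|h^\circ\|\|h^\circ\|_2$, and the first claim shows that $\int_0^\sigma \|h_s^\circ\| \, ds \le C$. The second claim follows from Gr\"{o}nwall's inequality.

\emph{The trace.} The matrix $B = \sum_{c \neq 1} B(c,c)$ satisfies $\|B\| \le 2\|\sum_c A_c^2\|$ and $\|B\|_1 \le 2N\|\ba\|_1$. By~\eqref{eq:v1}, the rate of $\Tr PMP$ is
\[\frac{\cV(B)}{N^2} \lesssim \frac{K\Psi}{N^2\eta}\|B\|\|B\|_1 \lesssim \frac{K^7N\Psi^5}{\eta^2} \lesssim \frac{K^7N^2\Psi^6}{\eta},\]
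so $|\Tr PMP| \lesssim K^{7/2}N\Psi^3$. The factorization used for~\eqref{eq:ebound} also shows that $\|h^\circ\|_1 \le \|\ba\|_1$. Since $h^\circ - g = P\xi$,
\[|\Tr (h^\circ)^2| \le |\Tr g^2| + \|\xi\|\|h^\circ + g\|_1 \lesssim d^2 + \frac{K^7N\Psi^4}{\eta},\]
and~\eqref{eq:ebound} gives the same bound for $|\Tr P\be P|$. Integrating the trace of~\eqref{eq:riccati0}, with $|\Tr h_0^\circ| \le Cd^2 \le CN\Psi^4$ and~\eqref{eq:rankone}, proves the third claim.
\end{proof}

\section{Local Resolvent Bounds}\label{sec:one}
It remains to improve the four bounds that involve a single resolvent. We keep the previous notation with $w_1 = w_2 = w \in \tilde{\cD}$ and drop the index $i$. The delicate quantity is $\Gamma(G)$. For it, \eqref{eq:v1} only bounds the fluctuations by $K\Psi$, which is no better than~\eqref{eq:b1}. The Hilbert-Schmidt bound in~\eqref{eq:b3} was included to overcome this.

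\begin{theorem}\label{thm:one} With overwhelming probability, for all $w \in \tilde{\cD}$ and $t \le \tau_w$,
\begin{enumerate}
\item $\|\Gamma(G)\| \lesssim K^{1/2}\Psi$,
\item $\|Y\| \lesssim K^{3/2}\Psi$ and $|S - m_t(z_t)| \lesssim K^2\Psi$, and
\item $|\langle f, Gf \rangle - S| \lesssim (K\Psi)^{1/2}$.
\end{enumerate}
\end{theorem}
\begin{proof} We apply $\Gamma$, $\cE$, and $\langle f, \cdot \, f \rangle$ to~\eqref{eq:ito} in turn. The adjoint of each martingale is obtained by replacing $G$ with $G^*$, so it is enough to check one of the two conditions in the definition of the rate.

\emph{The partial trace $\Gamma(G)$.} The initial value has norm at most $C\Psi^4$, and the drift satisfies
\[\|\Gamma(GZG)\| \le \|Z\|\|\Gamma(GG^*)\| \lesssim K^3\Psi^2/\eta.\]
By Lemma~\ref{lem:martingale}, it suffices to show that the martingale has rate $\lesssim K\Psi^2/\eta$. For $\varphi \in \cH_k$, let $V_\varphi = (\langle \varphi| \otimes 1)V$, which maps $\cH_n$ to $\cH_r$. If $\chi$ runs through an orthonormal basis of $\cH_k$, then
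\begin{equation}\label{eq:kraus}
\langle \chi, \Gamma(R)\varphi \rangle = \frac{d}{N}\Tr RV_\varphi^*V_\chi, \qquad \cE(R) = \frac{d}{N}\sum_\chi V_\chi RV_\chi^*.
\end{equation}
Fix a unit vector $\varphi$ and set $B_\chi = UA^{1/2}V_\varphi^*V_\chi A^{1/2}U$. By~\eqref{eq:var} and~\eqref{eq:kraus}, the quantity to be estimated is
\begin{equation}\label{eq:gammarate}
\frac{d^2}{N^2}\sum_\chi \cV(B_\chi) \le \frac{2d^2}{N^3}\sum_c\sum_\chi \Tr A_cB_\chi A_cB_\chi^* = \frac{2d}{N^2}\sum_c \Tr \big(\Phi(c) \, hc\big),
\end{equation}
where $\Phi(x) = V_\varphi G^*\cJ(x)GV_\varphi^*$ and $h = h_t(z_t, \bar{z}_t)$. The last equality holds separately for each $c$. The map $\Phi$ is completely positive and
\begin{equation}\label{eq:phitrace}
\Tr \Phi(1) = \frac{N}{d}\langle \varphi, \Gamma(G^*G)\varphi \rangle \lesssim \frac{NK\Psi}{d\eta}.
\end{equation}
Since $\|\cE(GG^*)\| \le C/\eta$, the term $c = 1$ in~\eqref{eq:gammarate} is $\lesssim K\Psi/(N\eta^2) \lesssim K\Psi^2/\eta$. We estimate the total contribution $v$ of the terms $c \neq 1$ in two ways.

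For a linear map $\Xi$ on $\cA$, let $C_\Xi = \sum_{u,u'} e_{uu'} \otimes \Xi(e_{uu'})$ be its Choi matrix, so that $\|C_\Xi\|_2 = \|\Xi\|_2$. We have $C_\Phi \geq 0$ and $\Tr C_\Phi = \Tr \Phi(1)$. By~\eqref{eq:swap} and~\eqref{eq:phitrace},
\begin{equation}\label{eq:first}
|v| = \frac{2d^2}{N^2}|\Tr C_\Phi C_{hP}| \le \frac{2d^2}{N^2}\Tr \Phi(1) \, \|hP\|_2 \lesssim \frac{dK\Psi}{N\eta}\|hP\|_2.
\end{equation}
For traceless $x$, the Ward identity gives $\tr(hx) = \tr(x \im Y)/\eta$. Hence~\eqref{eq:b1} and~\eqref{eq:b3} imply
\[\|hP\|_2 \le \|h^\circ\|_2 + \|Y\|/\eta \le CK^2(d + \Psi/\eta).\]

For the second estimate, let $Q$ be the Gram matrix of $\{B_\chi\}$. Every unit vector $\chi$ satisfies
\[\|B_\chi\|_2^2 \le \Tr \big(V_\varphi AV_\varphi^* \, V_\chi AV_\chi^*\big) \le \frac{N^2}{d^2}\|\Gamma(A)\|^2.\]
As $B_\chi$ is antilinear in $\chi$, the right side also bounds $\|Q\|$. Summing the middle expression over a basis gives $\Tr Q \le (N/d)^2\|\Gamma(A)\|\|\cE(A)\|$. Thus $\|Q\|_2 \le (\|Q\| \Tr Q)^{1/2} \lesssim (N/d)^2(K\Psi)^{3/2}$, and~\eqref{eq:v2} yields
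\begin{equation}\label{eq:second}
|v| \lesssim (K\Psi)^{3/2}\|\ba\|_2.
\end{equation}
Combining \eqref{eq:first}, \eqref{eq:second}, and~\eqref{eq:a2}, we arrive at
\[|v| \lesssim K^3\Psi\left(d + \frac{\Psi}{\eta}\right)\min\left\{\frac{d}{N\eta}, (K\Psi)^{1/2}\right\} \le \frac{K^3\Psi}{\eta}\left(\frac{d^2}{N} + K^{1/2}\Psi^{3/2}\right) \lesssim \frac{\Psi^2}{\eta}.\]
This proves the first claim.

\emph{The partial trace $\cE(G)$.} For $u \in \cH_r$, let $\tilde{V}_u = (1 \otimes \langle u|)V$. The identities~\eqref{eq:kraus} hold for these operators with $\Gamma$ and $\cE$ interchanged. If $u$ is a unit vector and $u'$ runs through an orthonormal basis, \eqref{eq:v1} gives
\[\frac{d^2}{N^2}\sum_{u'} \cV\big(UA^{1/2}\tilde{V}_u^*\tilde{V}_{u'}A^{1/2}U\big) \lesssim \frac{K\Psi}{\eta}\|\cE(A)\|\|\Gamma(A)\| \lesssim \frac{K^2\Psi^2}{\eta}.\]
The martingale part $M$ of $\cE(G)$ therefore satisfies $\|M\| \lesssim K\Psi$. The drift of $S = \tr \cE(G)$ is at most $C\|Z\|/\eta$, so $|S_t(z_t) - S_0(w)| \lesssim K^2\Psi$. By~\eqref{eq:wdot}, the derivative of $m_t(z_t)$ is at most $C|S - m_t(z_t)|$. Since $S_0 = m_0$, Gr\"{o}nwall's inequality proves the bound on $S - m_t(z_t)$.

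The traceless part vanishes at $t = 0$ and solves
\[dY = \left(h^\circ Y + P\cE(G\cT(G)G)\right) dt + P \, dM,\]
now with $h^\circ = h_t^\circ(z_t,z_t)$. The second drift term has norm $\lesssim K\Psi/\eta$. By Theorem~\ref{thm:two}, the norm of $h^\circ$ with respect to $|\cdot|_2$ is at most $C(\eta + \Psi^{1/2})/\eta$. By the Schwarz inequality, its norm with respect to $|\cdot|_\infty = \|\cdot\|$ is at most $C/\eta$. The Riesz-Thorin theorem for Schatten classes gives
\[|h^\circ Y|_p \le \frac{C}{\eta}\left(\eta + \Psi^{1/2}\right)^{2/p}|Y|_p.\]
We take $p = 200/\alpha$. The time integral of the coefficient on the right is at most $C + C\Psi^{1/p}\log N \le C$, so $|Y|_p \lesssim K\Psi$. The second claim follows because $\|Y\| \le d^{1/p}|Y|_p \le K^{1/2}|Y|_p$.

\emph{The matrix element.} The drift of $\langle f, Gf \rangle$ is at most $\|Z\|\langle f, (\im G)f \rangle/\eta \lesssim K^2\Psi/\eta$. By~\eqref{eq:v1}, its martingale part has rate $\lesssim K\Psi\langle f, Af \rangle^2/\eta \lesssim K\Psi/\eta$. So $\langle f, Gf \rangle$ changes by $\lesssim (K\Psi)^{1/2}$ along the curve. The same is true of $S$, and the two agree at $t = 0$.
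\end{proof}

Each of the six bounds defining $\tau$ has now been improved by a factor of at least $K^{1/2}$, up to logarithms, and we can conclude.

\begin{proof}[Proof of Theorem~\ref{thm:local}] Assume the events of Theorems~\ref{thm:two} and~\ref{thm:one}. By Lemma~\ref{lem:net} and Lipschitz continuity, the inequalities \eqref{eq:b1}--\eqref{eq:b3} are strict on all of $\cD_\tau$. If $\tau < 1$, compactness would produce points of $\cD_\tau$ at which one of them is not strict. Hence $\tau = 1$, and \eqref{eq:b1}--\eqref{eq:b3} hold for $H = H_1$ on $W + i[\eta_*,1]$. This contains the first claim.

For $\lambda_i \in W$, set $R_i = \im G(\lambda_i + i\eta_*)$, so that $|\psi_i\rangle\langle\psi_i| \le \eta_*R_i$. The second claim follows from this and $|m| \le 1$. For the third, \eqref{eq:b3} gives
\begin{equation}\label{eq:qij}
q_{ij} \vcentcolon= \sum_{c \neq 1}|\langle \psi_i, O_c\psi_j \rangle|^2 \le N\eta_*^2\sum_{c \neq 1}\av{O_cR_iO_cR_j} \le N\eta_*^2 \, K^5N\Psi^3 = K^5\Psi
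\end{equation}
whenever $\lambda_i, \lambda_j \in W$. Using this with $\alpha = \delta/4$, we find $q_{ij} \le N^{-\delta/5}$. It remains to expand $x$ in the basis $\{c\}$ and apply the Cauchy-Schwarz inequality.
\end{proof}

\section{Local Eigenvalue Statistics}\label{sec:sine}
In this section we show that the terms $c \neq 1$ drop out of the microscopic loop equations. The limit is then identified by the following result, which we state in the special case that we need.

\begin{theorem}[Bourgade and Huang {\cite[Theorem 1.9]{BH}}]\label{thm:bh} Let $\beta > 0$ be rational. Let $s_N(w) = b_N + \sum_i (x_i - w)^{-1}$ with $b_N \in \rr$ and $N$ random real points $x_i$. Suppose that for every $p \geq 1$
\begin{equation}\label{eq:loop}
\begin{split}
&\ee \left(\frac{2-\beta}{\beta}s_N'(w_1) + s_N(w_1)^2 + 1\right)\prod_{j=2}^p s_N(w_j)\\
&\qquad + \frac{2}{\beta}\,\ee \sum_{j=2}^p \partial_{w_j}\frac{s_N(w_1) - s_N(w_j)}{w_1 - w_j}\prod_{l \neq 1,j}s_N(w_l) \longrightarrow 0,
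\end{split}
\end{equation}
uniformly for $w_1, \dots, w_p$ in compact subsets of $\cc \setminus \rr$. Then $\sum_i \delta_{x_i}$ converges in distribution, with respect to the vague topology, to the $\mathrm{Sine}_\beta$ process of intensity $1/\pi$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:sine}] Choose $W$ with $E$ in its interior and set
\[s_N(w) = \frac{1}{\varrho}\left(S\left(E + \frac{w}{N\varrho}\right) + \frac{E}{2}\right).\]
This has the required form with $x_i = N\varrho(\lambda_i - E)$. Let $G_j$ and $S_j$ be evaluated at $z_j = E + w_j/(N\varrho)$, and write $F = \prod_{j \geq 2}s_N(w_j)$ and $F_j = \prod_{l \neq 1,j}s_N(w_l)$. We start from $1 + z_1S_1 = \av{HG_1}$ and integrate by parts in the Gaussian variables. By~\eqref{eq:selfenergy} and~\eqref{eq:cov},
\begin{equation}\label{eq:ibp}
\begin{split}
0 &= \ee \left(1 + z_1S_1 + S_1^2 + \tr Y(z_1)^2 + \frac{2-\beta}{N}\sum_c \varsigma_c\av{O_cG_1O_cG_1}\right)F\\
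&\qquad + \frac{2}{\beta\varrho N^2}\,\ee \sum_{j=2}^p\sum_c \av{O_cG_1O_cG_j^2}F_j.
\end{split}
\end{equation}
We have $1 + ES_1 + S_1^2 = \varrho^2(s_N(w_1)^2 + 1)$ and
\[\frac{\av{G_1^2}}{N} = \varrho^2s_N'(w_1), \qquad \frac{\av{G_1G_j^2}}{\varrho N^2} = \varrho^2\,\partial_{w_j}\frac{s_N(w_1) - s_N(w_j)}{w_1 - w_j}.\]
Also, $2 - \beta = (2-\beta)/\beta$ for $\beta \in \{1,2\}$. The right side of~\eqref{eq:ibp} is therefore $\varrho^2$ times the left side of~\eqref{eq:loop}, plus the contributions of $(z_1 - E)S_1$, of $\tr Y(z_1)^2$, and of the terms $c \neq 1$.

To bound these, let $a_i = |\lambda_i - E - i/N|^{-1}$ and $\bar{a} = N^{-1}\sum_i a_i$. With constants that now depend on the compact set, $|\lambda_i - z_j|^{-1} \le Ca_i \le CN$. For every $\alpha \in (0,\delta/4]$, Theorem~\ref{thm:local} and~\eqref{eq:dyadic} give
\[\bar{a} \le N^\alpha\av{|G(E + iN^{-1+\alpha})|} \lesssim N^\alpha.\]
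Hence $\bar{a}$, $|S_1|$, $|F|$, and $|F_j|$ are at most $N^\epsilon$ with overwhelming probability, for any $\epsilon > 0$. In particular, $(z_1 - E)S_1$ is negligible.

The numbers $q_{ij}$ from~\eqref{eq:qij} are at most $N^{-\delta/5}$ if both eigenvalues lie in $W$. For every $i$, they satisfy $\sum_j q_{ij} \le \|\sum_c O_c^2\| \le d^2$ by~\eqref{eq:dual} and~\eqref{eq:unital}. Since $a_i \le C$ when $\lambda_i \notin W$, the terms $c \neq 1$ multiplying $F$ or $F_j$ in~\eqref{eq:ibp} sum to at most
\[\frac{C}{N^2}\sum_{i,j}q_{ij}a_ia_j \le CN^{-\delta/5}\bar{a}^2 + C\frac{d^2}{N}\bar{a}.\]
Finally, take $\alpha = \delta/4$ and $z_* = E + i\eta_*$. Since $|P\cE(|\psi_i\rangle\langle\psi_i|)|_2 = q_{ii}^{1/2}/N$, the bound~\eqref{eq:b1} gives
\[|Y(z_1)|_2 \le \|Y(z_*)\| + \frac{1}{N}\sum_i q_{ii}^{1/2}\left|\frac{1}{\lambda_i - z_1} - \frac{1}{\lambda_i - z_*}\right| \le K^2\Psi + CN^{-\delta/10}\bar{a} + Cd\eta_*.\]
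The last term accounts for the eigenvalues outside $W$, and $d\eta_* \le N^{-1/2}$.

If $\epsilon$ is small, all the additional terms in~\eqref{eq:ibp} are thus bounded by a negative power of $N$ with overwhelming probability. They are also deterministically bounded by a power of $N$, so their expectations tend to zero. This proves~\eqref{eq:loop}, and Theorem~\ref{thm:bh} applies.
\end{proof}

\section{Gap Estimates for Few-Body Observables}\label{sec:gap}
We still have to verify~\eqref{eq:gap}. The spectrum of $\cE\cJ$ is known from the eigenvalue expansion of the second moments of the embedded ensembles~\cite{BRW,Kota}. We include a short proof of the one bound that was used. Upper signs refer to fermions and lower signs to bosons.

\begin{theorem} We have
\[\|\cE\cJ P\| \le \frac{r}{n}\,\frac{L \mp n}{L \mp r}.\]
Under Assumption~\ref{ass}, the right side is at most $3/4$.
\end{theorem}
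\begin{proof} Let $a_1, \dots, a_L$ be the annihilation operators. For operators $x$ on $\cH_j$ and $R$ on $\cH_{j+1}$, define
\[\cJ_j(x) = \frac{1}{j+1}\sum_l a_l^*xa_l, \qquad \cE_j(R) = \frac{1}{L \mp j}\sum_l a_lRa_l^*.\]
Then $\cJ_j(x)$ is the compression of $1 \otimes x$ to $\cH_{j+1}$, so $\cJ = \cJ_{n-1}\cdots\cJ_r$. Both maps are unital. They are adjoint to each other with respect to the normalized traces, because $\dim \cH_{j+1}/\dim \cH_j = (L \mp j)/(j+1)$. In particular, they send traceless operators to traceless operators. Let $\theta_j$ be their common squared norm on traceless operators, with $\theta_0 = 0$.

The relations $a_la_{l'}^* = \delta_{ll'} \mp a_{l'}^*a_l$ give
\[(j+1)(L \mp j)\,\cE_j\cJ_j = (L \mp 2j) + j(L \mp (j-1))\,\cJ_{j-1}\cE_{j-1}.\]
The numbers $\mu_j = (j+1)(L \mp j)\theta_j$ therefore satisfy $\mu_j \le L \mp 2j + \mu_{j-1}$, and so $\mu_j \le j(L \mp (j+1))$. It follows that
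\[\|\cE\cJ P\| \le \prod_{j=r}^{n-1}\theta_j \le \prod_{j=r}^{n-1}\frac{j}{j+1}\,\frac{L \mp (j+1)}{L \mp j} = \frac{r}{n}\,\frac{L \mp n}{L \mp r}.\]
Under Assumption~\ref{ass} we have $d^2 < N \le d\dim \cH_k$. Since $\dim \cH_j$ increases for $j \le L/2$, this forces $r < k$, that is, $r/n < 1/2$. The second factor is at most $3/2$ because $n \le L/2$.
\end{proof}

\end{document}
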